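\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[british]{babel}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gnp}{\mathbb{G}}
\newcommand{\Ent}{\mathbb{H}}
\newcommand{\Inf}{\mathbb{I}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Rind}{R_{\mathrm{ind}}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title{Induced Ramsey numbers of graphs with a given number of edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is a constant $C>0$ such that every graph $H$ with $m$ edges and no isolated vertices has induced Ramsey number
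\[
  \Rind(H)\le 2^{C\sqrt m}.
\]
This is best possible up to the value of $C$. It is a common strengthening of two theorems, each of which confirmed a conjecture of Erd\H{o}s: the bound $2^{O(\sqrt m)}$ of Sudakov for ordinary Ramsey numbers, and the bound $2^{O(k)}$ of Arag\~ao, Campos, Dahia, Filipe and Marciano for induced Ramsey numbers of graphs with $k$ vertices.
\end{abstract}

\maketitle

\section{Introduction}

Write $R(H)$ for the least $N$ such that each red/blue colouring of the edges of $K_N$ contains a monochromatic copy of the graph $H$. By classical results of Erd\H{o}s~\cite{Erd47} and of Erd\H{o}s and Szekeres~\cite{ES35},
\begin{equation}\label{eq:classical}
  2^{k/2}\le R(K_k)\le 4^k .
\end{equation}
Erd\H{o}s~\cite{Erd84} conjectured that the upper bound can be strengthened in two quite different ways.

The first is to count edges rather than vertices. He conjectured that
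\begin{equation}\label{eq:sudakov}
  R(H)\le 2^{O(\sqrt m)}
\end{equation}
whenever $H$ has $m$ edges and no isolated vertices. Alon, Krivelevich and Sudakov~\cite{AKS03} proved this for bipartite graphs, and proved it in general with an extra factor of $\log m$ in the exponent. Sudakov~\cite{Sud11} settled the conjecture in 2011, and Dragani\'c and Sudakov~\cite{DS26} have recently extended \eqref{eq:sudakov} to any fixed number of colours.

The second is to ask for an induced copy. The \emph{induced Ramsey number} $\Rind(H;r)$ is the smallest order of a graph $G$ with the following property: however the edges of $G$ are coloured with $r$ colours, some induced subgraph of $G$ is isomorphic to $H$ and has all of its edges in one colour. We write $\Rind(H)=\Rind(H;2)$. These numbers are finite by~\cite{Deu75,EHP75,Rod73}, and Erd\H{o}s conjectured that
\begin{equation}\label{eq:acdfm}
  \Rind(H)\le 2^{O(k)}
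\end{equation}
whenever $H$ has $k$ vertices. After work of Kohayakawa, Pr\"omel and R\"odl~\cite{KPR98}, Fox and Sudakov~\cite{FS08} and Conlon, Fox and Sudakov~\cite{CFS12}, this was proved by Arag\~ao, Campos, Dahia, Filipe and Marciano~\cite{ACDFM25}, who obtained the bound $r^{O(rk)}$ for $r$ colours. Off-diagonal versions followed in~\cite{ACFK26,ZKM26}, and Nenadov~\cite{Nen26} proved an off-diagonal bound with the optimal order in the exponent.

The bound \eqref{eq:acdfm} does not detect sparsity, and for a graph with $m$ edges it may give no more than $2^{O(m)}$. A theorem of Fox and Sudakov~\cite{FS08} on degenerate graphs gives $2^{O(\sqrt m\log^2 m)}$. Our main result is that the two conjectures hold simultaneously.

\begin{thm}\label{thm:main}
There is a constant $C>0$ such that
\[
  \Rind(H)\le 2^{C\sqrt m}
\]
for every graph $H$ with $m$ edges and no isolated vertices.
\end{thm}

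Since $\Rind(K_k)=R(K_k)$, the lower bound in \eqref{eq:classical} shows that Theorem~\ref{thm:main} is optimal apart from the constant. It implies \eqref{eq:sudakov} because $R(H)\le\Rind(H)$. It implies \eqref{eq:acdfm} because $m\le k^2/2$, and isolated vertices of $H$ can simply be added to the host graph. Neither result is used in the proof.

We will prove something more general. In a graph with $m$ edges, the $j$th largest degree is at most $2m/j$, and it turns out that a far slower decay is enough. Logarithms are to base $2$ throughout, and $\ln$ denotes the natural logarithm.

\begin{thm}\label{thm:taper}
There is a constant $C>0$ such that the following holds. Let $D>0$, and let $H$ be a graph with no isolated vertices. Suppose that its vertices can be ordered as $v_1,\dots,v_n$ so that each $v_j$ has at most
\begin{equation}\label{eq:taper}
  \frac{D}{\log^4(2+j/D)}
\end{equation}
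neighbours among $v_1,\dots,v_{j-1}$. Then $\Rind(H)\le 2^{CD}$.
\end{thm}

Our proofs of these theorems are specific to two colours. For fixed $r\ge3$ we obtain only $\Rind(H;r)\le 2^{O_r(\sqrt m\log m)}$, see Remark~\ref{rem:colours}, and we do not know how to remove the logarithm.

\subsection{An overview of our approach}

The host graph in~\cite{ACDFM25} is $\Gnp(N,1/2)$, but no binomial random graph can give Theorem~\ref{thm:main}. Indeed, let $H$ be the disjoint union of $K_k$ and a matching with $k^2$ edges, and let $N\le 2^{Ck}$. If $p\le 2^{-3C}$, then with high probability $\Gnp(N,p)$ contains no $K_k$, and otherwise its independence number is $O_C(k)$ with high probability. The host must therefore be dense in some places and sparse in others. This creates the main difficulty, since a colouring may use red in the dense places and blue in the sparse ones.

We divide $V(H)$ into parts $V_0,V_1,\dots$ of rapidly increasing size, whose vertices have fewer and fewer earlier neighbours. To each part we attach a density $p_i$, which is small enough that non-edges at $V_i$ are easy to obtain and large enough that edges are too. We then build a complete graph $\Gamma$ with a probability on each pair. Every large subset of $\Gamma$ contains, for every $i$, a large blow-up of $H[V_i\cup V_{i+1}\cup\cdots]$ in which edges have probability $p_i$ and non-edges have probability zero.

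Given a colouring of $\Gamma$, suppose that we have placed $V_0,\dots,V_{i-1}$ twice, once in red and once in blue, and that a large set $Y$ is joined to each placement in its own colour. A monochromatic copy of the rest of $H$ in one of the blow-ups inside $Y$ would finish the embedding. If there is no blue one, then a greedy embedding must get stuck, and this produces two large sets with many red pairs between them, all of probability $p_i$. By repeating this inside both sets we build a red clique that can accommodate $V_i$, together with a large common neighbourhood. In the same way, the absence of a red copy lets us place $V_i$ in blue. As the remaining part of $H$ becomes sparser, the cost of these steps decreases geometrically.

Several ingredients here come from earlier work. Building monochromatic books of increasing size, in order to remove the vertices of high degree, is the strategy of Sudakov~\cite{Sud11}. The greedy embedding is that of Graham, R\"odl and Ruci\'nski~\cite{GRR00}, and blow-ups placed on the lines of a plane appear in~\cite{BR91,KPR98}. The closest argument to ours is that of Nenadov~\cite{Nen26}, who combined such blow-ups with dependent random choice in order to double the order of a monochromatic subgraph.

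\subsection{Colourings that are chosen in advance}

In the outline above, the pairs are coloured before the random edges are revealed. In the real problem the colouring may depend on the graph, and this dependence is the central obstacle in~\cite{ACDFM25,Nen26}, where it is handled using hypergraph containers and the Sauer--Shelah inequality, respectively. We show that, in complete generality, it costs only a polynomial.

\begin{thm}\label{thm:swap}
Let $r\ge2$, let $H$ be a graph, and let $G$ be a random graph on a set $U$ of $t$ vertices whose edges appear independently, with arbitrary probabilities. Suppose that for each fixed colouring $c\colon\binom U2\to[r]$, with probability at least $1/2$ the graph $G$ contains an induced copy of $H$ whose edges all have the same colour under $c$. Then
\[
  \Rind(H;r)\le 2r^2t^5 .
\]
\end{thm}

The proof takes about a page. In a large random host, we reveal the colours of the edges at a few random vertices. After this, the colours inside a random set of $t$ vertices are almost independent, while very little has been learnt about which of its pairs are edges. Conditioning on a few variables to make the others almost independent is known as pinning, or correlation rounding~\cite{Mon08,RT12}, and Kozma and Samotij~\cite{KS23} used it to study lower tails in random graphs. The idea of fixing the colouring around a small set of vertices is also present in~\cite{ACDFM25}. As a by-product we obtain a short proof of the main theorem of~\cite{ACDFM25}, for any number of colours.

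\section{Reduction to a key lemma}\label{sec:reduction}

In this section we use Theorem~\ref{thm:swap} to reduce Theorems~\ref{thm:main} and~\ref{thm:taper} to a deterministic statement about weighted graphs.

\subsection{Preliminaries}

A \emph{weighted graph} $\Gamma$ is a finite set $V(\Gamma)$ together with a weight $w(xy)\in[0,1]$ for each pair of distinct vertices. An \emph{$r$-colouring} of $\Gamma$ assigns a colour in $[r]$ to every pair. A \emph{copy} of a graph $H$ in $\Gamma$ is an injection $\phi\colon V(H)\to V(\Gamma)$, and it is \emph{monochromatic} if all edges of $H$ are sent to pairs of the same colour. For distinct $u,v\in V(H)$, put
\[
  \pi_\phi(uv)=
  \begin{cases}
    w\big(\phi(u)\phi(v)\big) & \text{if } uv\in E(H),\\
    1-w\big(\phi(u)\phi(v)\big) & \text{otherwise.}
  \end{cases}
\]

\begin{defi}
Let $\kappa\ge0$. A copy $\phi$ of $H$ is \emph{$\kappa$-cheap} if
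\[
  \prod_{uv\in\binom S2}\pi_\phi(uv)\ge 2^{-\kappa|S|}\qquad\text{for every } S\subset V(H).
\]
\end{defi}

Since each factor is at most $1$, we have the following sufficient condition.

\begin{obs}\label{obs:cheap}
If $V(H)$ has an ordering such that $\prod_{u<v}\pi_\phi(uv)\ge2^{-\kappa}$ for every vertex $v$, then $\phi$ is $\kappa$-cheap.
\end{obs}

A second moment calculation turns cheap copies into induced ones.

\begin{lem}\label{lem:cheap}
Let $r\ge2$, let $H$ be a graph with $n$ vertices, and let $\Gamma$ be a weighted graph. If every $r$-colouring of $\Gamma$ contains a monochromatic $\kappa$-cheap copy of $H$, then
\[
  \Rind(H;r)\le 2r^2\big(3n\,2^\kappa v(\Gamma)\big)^5 .
\]
\end{lem}

\begin{proof}
Set $M=\lceil 2n2^\kappa\rceil\le 3n2^\kappa$ and $U=V(\Gamma)\times[M]$. Let $G$ be the random graph on $U$ in which $(x,i)$ and $(y,j)$ are adjacent with probability $w(xy)$ if $x\ne y$, independently, and are never adjacent if $x=y$. It suffices to check that $G$ satisfies the hypothesis of Theorem~\ref{thm:swap}, so fix a colouring $c\colon\binom U2\to[r]$.

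For each $\tau\colon V(\Gamma)\to[M]$, restricting $c$ to the set $U_\tau=\{(x,\tau(x)):x\in V(\Gamma)\}$ gives a colouring of $\Gamma$. Choose a monochromatic $\kappa$-cheap copy $\phi_\tau$ in this colouring, and let $\psi_\tau\colon V(H)\to U_\tau$ be the corresponding map. Let $\mathcal A_\tau$ be the event that $\psi_\tau$ is an isomorphism onto an induced subgraph of $G$, which has positive probability since $\phi_\tau$ is cheap. Define
\[
  X=\EE_\tau\bigg[\frac{\mathbf 1[\mathcal A_\tau]}{\PP(\mathcal A_\tau)}\bigg],
\]
where $\tau$ is uniformly distributed. Then $\EE[X]=1$, and if $X>0$, then $G$ contains an induced copy of $H$ that is monochromatic under $c$.

Given $\tau$ and $\tau'$, let $S=\{v\in V(H):\psi_\tau(v)\in U_{\tau'}\}$. The event $\mathcal A_{\tau'}$ depends only on pairs inside $U_{\tau'}$, so it is independent of the conditions that $\mathcal A_\tau$ imposes on pairs not contained in $\psi_\tau(S)$. As $\phi_\tau$ is $\kappa$-cheap, it follows that
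\[
  \PP(\mathcal A_\tau\cap\mathcal A_{\tau'})\le 2^{\kappa|S|}\,\PP(\mathcal A_\tau)\,\PP(\mathcal A_{\tau'}).
\]
For fixed $\tau$ and uniformly random $\tau'$, the size of $S$ has distribution $\mathrm{Bin}(n,1/M)$. Hence
\[
  \EE[X^2]\le\Big(1+\frac{2^\kappa}{M}\Big)^n\le e^{1/2}<2,
\]
and so $\PP(X>0)\ge1/2$, by the Cauchy--Schwarz inequality.
\end{proof}

\begin{remark}\label{rem:colours}
Let $\Gamma$ have $R(H;r)$ vertices, where $R(H;r)$ is the ordinary $r$-colour Ramsey number. If $H$ has $k$ vertices and all weights equal $1/2$, then every copy is $(k/2)$-cheap. Since $R(H;r)\le r^{rk}$, Lemma~\ref{lem:cheap} recovers the bound $\Rind(H;r)\le r^{O(rk)}$ of~\cite{ACDFM25}.

If $H$ has $m$ edges and no isolated vertices, then it is $\sqrt{2m}$-degenerate and has at most $2m$ vertices. With all weights equal to $1/(2m)$, every copy is therefore $(\sqrt{2m}\log(2m)+2)$-cheap. Combining this with the bound $R(H;r)\le r^{16r\sqrt m}$ of~\cite[Theorem~1.4]{DS26} gives $\Rind(H;r)\le 2^{O_r(\sqrt m\log m)}$.
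\end{remark}

\subsection{The key lemma}

To avoid the logarithm, we need a weighted graph with many different weights.

\begin{lem}\label{lem:key}
There is a constant $C_0>0$ such that the following holds. If $H$ and $D$ are as in Theorem~\ref{thm:taper}, then there is a weighted graph $\Gamma$ with at most $2^{C_0D}$ vertices, every red/blue colouring of which contains a monochromatic $34D$-cheap copy of $H$.
\end{lem}

Note that $v_n$ is not isolated, so it has an earlier neighbour, and \eqref{eq:taper} gives $\log^4(2+n/D)\le D$. Using the elementary inequality $\log^4z\le21z$ for $z\ge1$, we deduce that
\begin{equation}\label{eq:logn}
  D\ge1\qquad\text{and}\qquad \log n\le\log D+D^{1/4}\le 4D^{1/4}.
\end{equation}

\begin{proof}[Proof that Lemma~\ref{lem:key} implies Theorem~\ref{thm:taper}]
Apply Lemma~\ref{lem:cheap} with $r=2$ and $\kappa=34D$ to the weighted graph given by Lemma~\ref{lem:key}. By \eqref{eq:logn}, the resulting bound is $2^{O(D)}$.
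\end{proof}

\begin{proof}[Proof that Theorem~\ref{thm:taper} implies Theorem~\ref{thm:main}]
Order the vertices of $H$ by decreasing degree, so that $v_j$ has at most $\min\{j,2m/j\}\le\sqrt{2m}$ earlier neighbours. We claim that this is at most \eqref{eq:taper} with $D=12\sqrt m$. If $j\le D$, then \eqref{eq:taper} is at least $D/\log^43\ge\sqrt{2m}$. If $j>D$, then $\log^4(2+j/D)\le63j/D$, so \eqref{eq:taper} is at least $D^2/(63j)\ge2m/j$.
\end{proof}

\subsection{Structure of the paper}

We construct $\Gamma$ in Section~\ref{sec:host}. In Section~\ref{sec:books} we show that a set which fails to contain the sparse part of $H$ in one colour contains a large book in the other, and in Section~\ref{sec:key} we deduce Lemma~\ref{lem:key}. Theorem~\ref{thm:swap} is proved in Section~\ref{sec:swap}, which is independent of the rest of the paper.

\section{The weighted host graph}\label{sec:host}

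Fix $H$, $D$ and the ordering $v_1,\dots,v_n$ until the end of Section~\ref{sec:key}. For $i\ge0$, let
\begin{equation}\label{eq:params}
  n_i=2^{2^i}D,\qquad p_i=2^{-2^{i+1}}\qquad\text{and}\qquad \Delta_i=16^{1-i}D .
\end{equation}
Let $V_0=\{v_j:j\le n_0\}$, and let $V_i=\{v_j:n_{i-1}<j\le n_i\}$ for $i\ge1$. Since $D\ge1$, the non-empty parts are $V_0,\dots,V_{J-1}$ for some $J\le\min\{n,\,2+\log\log n\}$. Write $V_{\ge i}$ for the union of the parts with index at least $i$. If $i\ge1$ and $j>n_{i-1}$, then $\log(2+j/D)>2^{i-1}$, so \eqref{eq:taper} implies that for every $i\ge0$,
\begin{equation}\label{eq:backdeg}
  \text{each vertex of $V_{\ge i}$ has at most $\Delta_i$ earlier neighbours in $H$.}
\end{equation}

For $0\le i<J$, let $F_i$ be the weighted graph on $V_{\ge i}$ in which the edges of $H$ have weight $p_i$ and all other pairs have weight zero. An \emph{exact copy} of one weighted graph in another is an injection that preserves every weight. In a colouring, an exact copy is \emph{red} if all of its pairs of positive weight are red, and similarly for blue.

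The following lemma is a weighted version of a construction of Brown and R\"odl~\cite{BR91}.

\begin{lem}\label{lem:plane}
For every weighted graph $F$ with $f\ge1$ vertices, there is a weighted graph $A$ with $q$ vertices, where $2\le q\le2^{10}f^8$, in which every set of at least $q^{3/4}/2$ vertices contains an exact copy of $F$.
\end{lem}

\begin{proof}
Choose a prime $P$ with $16f^4\le P\le32f^4$, and let $V(A)=\mathbb F_P^2$, so that $q=P^2$. For each of the $P(P+1)$ affine lines $\ell$, independently choose a uniformly random map $\lambda_\ell\colon\ell\to V(F)$. Two distinct points $x,y$ lie on a unique line $\ell$. Give them the weight of $\lambda_\ell(x)\lambda_\ell(y)$ in $F$, or weight zero if $\lambda_\ell(x)=\lambda_\ell(y)$.

A set $X$ contains an exact copy of $F$ if $\lambda_\ell(X\cap\ell)=V(F)$ for some line $\ell$. If $|X|\ge P^{3/2}/2\ge2f^2P$, then, since each point lies on $P+1$ lines, the probability that there is no such line is at most
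\[
  \prod_\ell f e^{-|X\cap\ell|/f}=\exp\Big((P+1)\big(P\ln f-|X|/f\big)\Big)\le e^{-P(P+1)}<2^{-q}.
\]
A union bound over $X$ completes the proof.
\end{proof}

Apply Lemma~\ref{lem:plane} to the disjoint union of $F_0,\dots,F_{J-1}$, with weight zero between different members, and fix the resulting $A$ and $q$. This union has at most $n^2$ vertices, so
\begin{equation}\label{eq:q}
  q\le2^{10}n^{16}.
\end{equation}

Let $h\ge1$ be an integer, to be chosen in Section~\ref{sec:key}. We take $\Gamma$ to be the $h$th lexicographic power of $A$. That is, $V(\Gamma)=V(A)^h$, and the weight of two distinct words $x$ and $y$ is the weight of $x_jy_j$ in $A$, where $j$ is the first position at which they differ. Write $N=q^h$ for the number of vertices of $\Gamma$.

A \emph{block} is the set of all words with a given prefix, so $V(\Gamma)$ and all singletons are blocks. A block with more than one element is partitioned into $q$ blocks of equal size, its \emph{children}, which are indexed by $V(A)$. We measure a set $Y\subset V(\Gamma)$ by
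\[
  \norm Y=\max_B\frac{|Y\cap B|}{|B|^{3/4}},
\]
where the maximum is over all blocks. Note that $\norm{V(\Gamma)}=N^{1/4}$. The point of this definition is that the next lemma loses only a factor of $2q$, however the set $Y$ is positioned.

\begin{lem}\label{lem:frame}
Let $0\le i<J$, and let $Y\subset V(\Gamma)$ satisfy $\norm Y>1$. Then there are disjoint blocks $B_v$, for $v\in V_{\ge i}$, such that:
\begin{enumerate}
  \item[(a)] $|Y\cap B_v|\ge\norm Y\,|B_v|^{3/4}/(2q)$ for every $v$;
  \item[(b)] for $u\ne v$, every pair between $B_u$ and $B_v$ has the weight that $uv$ has in $F_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $B$ be a block that attains the maximum in the definition of $\norm Y$. Since $\norm Y>1$, it is not a singleton. Each child $B'$ of $B$ satisfies
\[
  |Y\cap B'|\le\norm Y\,|B'|^{3/4}=q^{-3/4}\,|Y\cap B|.
\]
Call $B'$ \emph{heavy} if $|Y\cap B'|\ge|Y\cap B|/(2q)$. The heavy children contain at least half of $Y\cap B$, so there are at least $q^{3/4}/2$ of them. By the choice of $A$, their indices contain an exact copy of $F_i$. The corresponding children satisfy (b) by the definition of $\Gamma$, and satisfy (a) because $|Y\cap B|=\norm Y\,|B|^{3/4}$.
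\end{proof}

\section{Finding monochromatic books}\label{sec:books}

Throughout this section, fix a red/blue colouring of $\Gamma$ and an index $0\le i<J$. Both lemmas below also hold with the colours exchanged. The first says that the absence of a blue copy of $F_i$ forces a red bipartite graph of any prescribed density.

\begin{lem}\label{lem:pair}
Let $0<\rho<1$, and let $Y\subset V(\Gamma)$ satisfy $\norm Y>1$. If $Y$ contains no blue exact copy of $F_i$, then there are disjoint non-empty sets $X_1,X_2\subset Y$ such that:
\begin{enumerate}
  \item[(a)] every pair between $X_1$ and $X_2$ has weight $p_i$;
  \item[(b)] every vertex of $X_1$ has at least $\rho|X_2|$ red neighbours in $X_2$;
  \item[(c)] if $a\in\{1,2\}$ and $X'\subset X_a$, then
  \[
    \norm{X'}\ge\frac{|X'|}{|X_a|}\cdot\frac{(1-\rho)^{\Delta_i}}{2qn}\cdot\norm Y .
  \]
\end{enumerate}
\end{lem}

\begin{proof}
Take the blocks $B_v$ given by Lemma~\ref{lem:frame}, and try to embed the vertices of $V_{\ge i}$ in order. For each unembedded $v$ we keep a candidate set $C_v$, initially equal to $Y\cap B_v$. To embed $u$, we look for a vertex $x\in C_u$ that has at least $(1-\rho)|C_v|$ blue neighbours in $C_v$ for every later neighbour $v$ of $u$. If there is one, then we map $u$ to $x$ and replace each of these sets $C_v$ by the blue neighbourhood of $x$ in it. By \eqref{eq:backdeg}, we always have
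\[
  |C_v|\ge(1-\rho)^{\Delta_i}|Y\cap B_v|>0 .
\]

If every vertex were embedded, then we would obtain a blue exact copy of $F_i$, by Lemma~\ref{lem:frame}(b). So the process fails at some vertex $u$. By the pigeonhole principle, there are a later neighbour $v$ of $u$ and a set $X_1\subset C_u$ with $|X_1|\ge|C_u|/n$, each of whose vertices has fewer than $(1-\rho)|C_v|$ blue neighbours in $X_2=C_v$. Now (a) and (b) hold. For (c), use $\norm{X'}\ge|X'|/|B|^{3/4}$ with $B=B_u$ or $B=B_v$, together with Lemma~\ref{lem:frame}(a).
\end{proof}

\begin{defi}
A \emph{red $i$-book} is a pair $(K,Y')$ of disjoint subsets of $V(\Gamma)$ such that every pair in $K\cup Y'$ that meets $K$ is red and has weight $p_i$. Blue $i$-books are defined in the same way.
\end{defi}

We build a book by doubling the size of $K$ repeatedly. To record the cost of one doubling, define for $b\ge1$
\begin{equation}\label{eq:eta}
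  \eta_i(b)=\Delta_i\log\Big(1+\frac b{\Delta_i}\Big)+b\log\Big(1+\frac{\Delta_i}b\Big)
\end{equation}
and
\begin{equation}\label{eq:ell}
  \ell_i(b)=2\eta_i(b)+\sqrt{\eta_i(b)\log N}+\log(4qn).
\end{equation}
For $j\ge0$, let $L_i(j)=\sum_{a=0}^{j-1}\ell_i(2^a)$.

\begin{lem}\label{lem:book}
Let $j\ge0$, and let $Y\subset V(\Gamma)$ satisfy $\norm Y>2^{L_i(j)}$. If $Y$ contains no blue exact copy of $F_i$, then it contains a red $i$-book $(K,Y')$ with
\[
  |K|=2^j-1\qquad\text{and}\qquad \norm{Y'}\ge2^{-L_i(j)}\norm Y .
\]
\end{lem}

\begin{proof}
We use induction on $j$. For $j=0$, take $(\emptyset,Y)$. For $j\ge1$, set $b=2^{j-1}$ and $\eta=\eta_i(b)$, and apply Lemma~\ref{lem:pair} with $\rho=b/(b+\Delta_i)$ to obtain $X_1$ and $X_2$. By \eqref{eq:eta},
\begin{equation}\label{eq:rho}
  (1-\rho)^{\Delta_i}\ge2^{-\eta}\qquad\text{and}\qquad \rho\ge2^{-\eta/b}.
\end{equation}
The next step is a standard application of dependent random choice, see~\cite{FS11}.

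\begin{claim}\label{claim:drc}
There is a set $U\subset X_1$ with $\norm U\ge2^{-\ell_i(b)}\norm Y$, such that the common red neighbourhood $W\subset X_2$ of any $b$ vertices of $U$ satisfies $\norm W\ge2^{-\ell_i(b)}\norm Y$.
\end{claim}

\begin{proof}
Let $s=\big\lceil b\sqrt{(\log N)/\eta}\,\big\rceil$ and $\theta=\rho N^{-b/s}$. Choose $s$ vertices of $X_2$ independently and uniformly at random, and let $U_0$ be their common red neighbourhood in $X_1$. By Lemma~\ref{lem:pair}(b), we have $\EE|U_0|\ge\rho^s|X_1|$. Call a $b$-subset of $X_1$ \emph{poor} if it has fewer than $\theta|X_2|$ common red neighbours in $X_2$. The expected number of poor sets in $U_0$ is at most
\[
  |X_1|N^{b-1}\theta^s=\frac{\rho^s|X_1|}N\le\frac{\rho^s|X_1|}2 .
\]
Thus, for some outcome, deleting a vertex from each poor set leaves a set $U$ with $|U|\ge\rho^s|X_1|/2$ and no poor subsets. By \eqref{eq:rho} and the choice of $s$, both $\rho^s$ and $\theta$ are at least $2^{-\eta-\sqrt{\eta\log N}}$. The claim now follows from Lemma~\ref{lem:pair}(c), \eqref{eq:rho} and \eqref{eq:ell}.
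\end{proof}

Since $L_i(j)=L_i(j-1)+\ell_i(b)$, the induction hypothesis applies to $U$. It gives a red $i$-book $(K_1,Y_1)$ in $U$ with $|K_1|=b-1$ and $\norm{Y_1}>1$. Add a vertex of $Y_1$ to $K_1$, obtaining a set $K_1'\subset U$ of size $b$ in which all pairs are red and have weight $p_i$.

Let $W$ be the common red neighbourhood of $K_1'$ in $X_2$. By Claim~\ref{claim:drc}, the induction hypothesis also applies to $W$, and gives a red $i$-book $(K_2,Y')$ in $W$ with $|K_2|=b-1$ and
\[
  \norm{Y'}\ge2^{-L_i(j-1)}\norm W\ge2^{-L_i(j)}\norm Y .
\]
All pairs between $K_1'$ and $W$ are red, and they have weight $p_i$ by Lemma~\ref{lem:pair}(a). Hence $(K_1'\cup K_2,Y')$ is the required book.
\end{proof}

\section{Proof of Lemma~\ref{lem:key}}\label{sec:key}

For $0\le i<J$, let $j_i$ be the least integer with $2^{j_i}-1\ge|V_i|$, and write $L_i=L_i(j_i)$. Thus $L_i$ is the sum of $\ell_i(b)$ over all powers of two with $1\le b\le|V_i|$. We first bound the total cost of the books, and then check that the copies they produce are cheap.

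\begin{lem}\label{lem:sum}
There is an absolute constant $C_1$ such that
\[
  \sum_{i=0}^{J-1}L_i\le C_1\big(D+\sqrt{D\log N}\big).
\]
\end{lem}

\begin{proof}
Fix $i$, and consider the powers of two with $1\le b\le|V_i|$. Since $\ln(1+y)\le\sqrt y$ for all $y\ge0$, we have $\eta_i(b)\le3\sqrt{b\Delta_i}$. Summing geometric series, the values $b<\Delta_i$ therefore contribute $O(\Delta_i)$ to $\sum_b\eta_i(b)$, and $O(\sqrt{\Delta_i})$ to $\sum_b\sqrt{\eta_i(b)}$.

Every other value of $b$ satisfies
\[
  1\le\frac b{\Delta_i}\le\frac{n_i}{\Delta_i}\le2^{2^i+4i}\le2^{3\cdot2^i},
\]
by \eqref{eq:params}. There are at most $3\cdot2^i+1$ such values, and for each of them
\[
  \eta_i(b)\le\Delta_i\big(\log(b/\Delta_i)+3\big)\le6\cdot2^i\Delta_i .
\]
As $\Delta_i=16^{1-i}D$, it follows that
\[
  \sum_b\eta_i(b)=O\big(4^{-i}D\big)\qquad\text{and}\qquad\sum_b\sqrt{\eta_i(b)}=O\big(2^{-i/2}\sqrt D\big),
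\]
and both bounds are summable over $i$. Finally, there are $O(\log^2n)$ pairs $(i,b)$ in total. By \eqref{eq:q} and \eqref{eq:logn}, the terms $\log(4qn)$ in \eqref{eq:ell} thus contribute $O(\log^3n)=O(D)$.
\end{proof}

\begin{lem}\label{lem:cost}
Let $0\le i\le J$, and let $\phi$ be a copy of $H$ in $\Gamma$ with the following properties.
\begin{enumerate}
  \item[(a)] If $u\in V_a$ for some $a<i$, and $v$ comes after $u$, then $\phi(u)\phi(v)$ has weight $p_a$.
  \item[(b)] If $i<J$, then the restriction of $\phi$ to $V_{\ge i}$ is an exact copy of $F_i$.
\end{enumerate}
Then $\phi$ is $34D$-cheap.
\end{lem}

\begin{proof}
Let $v\in V_b$. Each edge from $v$ to an earlier vertex is sent to a pair of weight $p_a$ for some $a\le b$, and $p_a\ge p_b$. By \eqref{eq:backdeg} and \eqref{eq:params}, the product of $\pi_\phi$ over these edges is at least
\[
  p_b^{\Delta_b}=2^{-32\cdot8^{-b}D}\ge2^{-32D}.
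\]
Now let $u$ be an earlier non-neighbour of $v$. If $u\in V_{\ge i}$, then $\pi_\phi(uv)=1$. If $u\in V_a$ with $a<i$, then $\pi_\phi(uv)=1-p_a\ge4^{-p_a}$. Since
\[
  \sum_{a\ge0}p_a|V_a|\le D\sum_{a\ge0}2^{-2^a}\le D,
\]
the product over all earlier non-neighbours is at least $2^{-2D}$. The lemma follows from Observation~\ref{obs:cheap}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Let $C_2$ be a sufficiently large absolute constant, and set $h=\lceil C_2D/\log q\rceil$. Then
\[
  C_2D\le\log N\le C_2D+\log q=O(D),
\]
by \eqref{eq:q} and \eqref{eq:logn}, so $\Gamma$ has $2^{O(D)}$ vertices. Moreover, by Lemma~\ref{lem:sum} and the choice of $C_2$,
\begin{equation}\label{eq:budget}
  2\sum_{i=0}^{J-1}L_i<\frac{\log N}4 .
\end{equation}

Suppose that some red/blue colouring of $\Gamma$ contains no monochromatic $34D$-cheap copy of $H$. We will find sets $V(\Gamma)=Y_0\supset Y_1\supset\dots\supset Y_J$ with
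\begin{equation}\label{eq:invariant}
  \log\norm{Y_i}\ge\frac{\log N}4-2\sum_{a<i}L_a ,
\end{equation}
and, for each $0\le a<J$ and each colour $c$, a set $K_a^c\subset Y_a$ of size $|V_a|$ such that $(K_a^c,Y_{a+1})$ is an $a$-book of colour $c$.

Note that \eqref{eq:invariant} holds for $i=0$. Let $0\le i<J$, and suppose that we have found $Y_0,\dots,Y_i$ and the sets $K_a^c$ with $a<i$. We claim that $Y_i$ contains no exact copy of $F_i$ in either colour. Indeed, given one in colour $c$, extend it to $H$ by mapping $V_a$ bijectively to $K_a^c$ for each $a<i$. All vertices of $V_{\ge a+1}$ are then mapped into $Y_{a+1}$. By the definition of a book, the resulting copy of $H$ has colour $c$ and satisfies the hypotheses of Lemma~\ref{lem:cost}. It is therefore $34D$-cheap, contrary to our assumption.

By \eqref{eq:budget} and \eqref{eq:invariant}, we have $\norm{Y_i}>2^{2L_i}$. As $Y_i$ contains no blue exact copy of $F_i$, Lemma~\ref{lem:book} gives a red $i$-book $(K,Y')$ in $Y_i$ with $|K|\ge|V_i|$ and $\norm{Y'}\ge2^{-L_i}\norm{Y_i}>2^{L_i}$. As $Y'$ contains no red exact copy of $F_i$, the same lemma gives a blue $i$-book $(K',Y_{i+1})$ in $Y'$ with $|K'|\ge|V_i|$ and $\norm{Y_{i+1}}\ge2^{-2L_i}\norm{Y_i}$. Taking $K_i^{\mathrm{red}}\subset K$ and $K_i^{\mathrm{blue}}\subset K'$ of size $|V_i|$ completes the step.

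Finally, map $V_a$ bijectively to $K_a^{\mathrm{red}}$ for every $0\le a<J$. This is a red copy of $H$, and it is $34D$-cheap by Lemma~\ref{lem:cost} with $i=J$. This contradiction proves the lemma.
\end{proof}

\section{Removing the dependence of the colouring on the graph}\label{sec:swap}

It remains to prove Theorem~\ref{thm:swap}. We write $\Ent$ for entropy, $\Inf$ for mutual information and $\KL$ for relative entropy, all measured in bits. Besides the chain rule and the fact that conditioning does not increase entropy, we use two standard inequalities, see~\cite{CT06}. If $X_1,\dots,X_k$ are independent, then for any random variable $T$,
\begin{equation}\label{eq:superadd}
  \sum_{i=1}^k\Inf(X_i;T)\le\Inf(X_1,\dots,X_k;T).
\end{equation}
If $\mu$ and $\nu$ are probability measures on a finite set and $\mu(\mathcal B)=1$, then
\begin{equation}\label{eq:support}
  \KL(\mu\,\|\,\nu)\ge\log\big(1/\nu(\mathcal B)\big).
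\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:swap}]
For $f\in\binom U2$, let $w(f)$ be the probability that $f$ is an edge of $G$. Set
\[
  s=rt^2\qquad\text{and}\qquad M=2r^2t^4 .
\]
Let $\Omega$ be the set of pairs $\{(x,i),(y,j)\}\subset U\times[M]$ with $x\ne y$. Let $G^*$ be the random graph on $U\times[M]$ that contains each such pair with probability $w(xy)$, independently, and has no other edges. It has $2r^2t^5$ vertices.

Suppose, for a contradiction, that every outcome of $G^*$ has an $r$-colouring of its edges with no monochromatic induced copy of $H$, and fix one such colouring for each outcome. For $e\in\Omega$, let $Z_e$ be the colour of $e$ if $e$ is an edge of $G^*$, and let $Z_e=0$ otherwise. Write $X_e=\mathbf 1[Z_e\ne0]$. The variables $X_e$ are independent, and each $Z_e$ takes at most $r+1\le2^r$ values.

We identify a map $\sigma\colon U\to[M]$ with the set $\{(x,\sigma(x)):x\in U\}$, and for $f=xy$ we write $\sigma(f)=\{(x,\sigma(x)),(y,\sigma(y))\}\in\Omega$. Let $\sigma,\sigma_1,\dots,\sigma_s$ be uniformly random such maps, independent of each other and of $G^*$. The vector
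\[
  Y=(Y_f)_{f\in\binom U2},\qquad\text{where}\qquad Y_f=Z_{\sigma(f)},
\]
describes the coloured graph induced on $\sigma$. For $0\le j\le s$, let $T_j$ be the random variable that records $\sigma_1,\dots,\sigma_j$, together with the value of $Z_e$ for every $e\in\Omega$ that meets $\sigma_1\cup\dots\cup\sigma_j$. We first show that, for a suitable $j$, the coordinates of $Y$ are almost independent once $T_j$ is known.

\begin{claim}\label{claim:indep}
There is $0\le j<s$ such that
\[
  \sum_f\Ent(Y_f\mid\sigma,T_j)-\Ent(Y\mid\sigma,T_j)<\frac12 .
\]
\end{claim}

\begin{proof}
Let $a_j(f)=\Ent(Y_f\mid\sigma,T_j)$, and note that $0\le a_j(f)\le r$. The coordinates of $\sigma$ outside $f$ are independent of $(G^*,\sigma(f),T_j)$, so we also have $a_j(f)=\Ent(Y_f\mid\sigma(f),T_j)$. The main point is that, for all $f$ and $j<s$,
\begin{equation}\label{eq:pin}
  \Ent\big(Y_f\mid\sigma,T_j,(Y_g)_{g\ne f}\big)\ge a_{j+1}(f).
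\end{equation}
To see this, obtain $\sigma'$ from $\sigma$ by resampling its two coordinates in $f$ independently. Define $T'$ in the same way as $T_{j+1}$, with $\sigma'$ in place of $\sigma_{j+1}$. The map $\sigma'$ is uniform and independent of $(G^*,\sigma(f),\sigma_1,\dots,\sigma_j)$, so
\[
  \Ent(Y_f\mid\sigma(f),T')=a_{j+1}(f).
\]
Now $(\sigma(f),T')$ determines $\sigma$ and $T_j$. It also determines $Y_g$ for every $g\ne f$, because $g$ has a vertex outside $f$, and hence $\sigma(g)$ meets $\sigma'$. This proves \eqref{eq:pin}.

By the chain rule and \eqref{eq:pin}, we have $\Ent(Y\mid\sigma,T_j)\ge\sum_fa_{j+1}(f)$. The quantity in the claim is therefore at most $\sum_f\big(a_j(f)-a_{j+1}(f)\big)$. Summed over $0\le j<s$, this telescopes to at most $r\binom t2<s/2$, and the claim follows.
\end{proof}

Fix such a $j$, and write $T=T_j$. We next show that $T$ says little about which pairs of $\sigma$ are edges.

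\begin{claim}\label{claim:marginals}
We have $\sum_f\Inf(X_{\sigma(f)};T\mid\sigma)\le1/2$.
\end{claim}

\begin{proof}
At most $st^2M$ elements of $\Omega$ meet $\sigma_1\cup\dots\cup\sigma_j$, and these maps are independent of $G^*$. By \eqref{eq:superadd}, it follows that
\[
  \sum_{e\in\Omega}\Inf(X_e;T)\le\Inf\big((X_e)_{e\in\Omega};T\big)\le\Ent(T\mid\sigma_1,\dots,\sigma_j)\le rst^2M .
\]
The map $\sigma$ is independent of $(G^*,T)$, and contains any given $e\in\Omega$ with probability $M^{-2}$. The sum in the claim is thus equal to $M^{-2}\sum_e\Inf(X_e;T)$, which is at most $rst^2/M=1/2$.
\end{proof}

Let $\mu$ be the conditional law of $Y$ given $(\sigma,T)$, and let $\mu_f$ be its marginals. Let $\gamma_f$ be the distribution $\mu_f$ conditioned on being non-zero, or an arbitrary distribution on $[r]$ if $\mu_f(0)=1$. Define a distribution $\nu_f$ on $\{0,1,\dots,r\}$ by
\[
  \nu_f(0)=1-w(f)\qquad\text{and}\qquad\nu_f(c)=w(f)\gamma_f(c)\quad\text{for } c\in[r],
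\]
and let $\nu=\bigotimes_f\nu_f$. Since $\nu$ is a product measure,
\begin{equation}\label{eq:split}
  \KL(\mu\,\|\,\nu)=\KL\Big(\mu\,\Big\|\,\bigotimes_f\mu_f\Big)+\sum_f\KL(\mu_f\,\|\,\nu_f).
\end{equation}
The expectation of the first term on the right is the quantity bounded in Claim~\ref{claim:indep}. By the choice of $\gamma_f$, the term $\KL(\mu_f\,\|\,\nu_f)$ equals the relative entropy of the Bernoulli distribution with mean $1-\mu_f(0)$ with respect to that with mean $w(f)$. As $\PP(X_{\sigma(f)}=1\mid\sigma)=w(f)$, its expectation is $\Inf(X_{\sigma(f)};T\mid\sigma)$. By \eqref{eq:split} and the two claims, there is therefore an outcome of $(\sigma,T)$ for which
\begin{equation}\label{eq:small}
  \KL(\mu\,\|\,\nu)<1 .
\end{equation}

Let $\mathcal B$ be the set of vectors in $\{0,1,\dots,r\}^{\binom U2}$ that describe a coloured graph with no monochromatic induced copy of $H$. Since $Y$ describes an induced subgraph of $G^*$, we have $\mu(\mathcal B)=1$. On the other hand, we can sample from $\nu$ by first colouring each pair $f$ according to $\gamma_f$, and then, independently, keeping only the edges of $G$. Applying the hypothesis of the theorem to each outcome of this colouring gives $\nu(\mathcal B)\le1/2$. By \eqref{eq:support}, this contradicts \eqref{eq:small}, and the proof is complete.
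\end{proof}

\begin{thebibliography}{99}
\footnotesize

\bibitem{AKS03} N.~Alon, M.~Krivelevich and B.~Sudakov, Tur\'an numbers of bipartite graphs and related Ramsey-type questions, \emph{Combin. Probab. Comput.} \textbf{12} (2003), 477--494.

\bibitem{ACFK26} B.~Andrades, M.~Campos, R.~Filipe and A.~Kats, Off-diagonal induced Ramsey numbers, arXiv:2611.06886, 2026.

\bibitem{ACDFM25} L.~Arag\~ao, M.~Campos, G.~Dahia, R.~Filipe and J.~P.~Marciano, An exponential upper bound for induced Ramsey numbers, arXiv preprint, 2025.

\bibitem{BR91} J.~I.~Brown and V.~R\"odl, A Ramsey type problem concerning vertex colourings, \emph{J. Combin. Theory Ser. B} \textbf{52} (1991), 45--52.

\bibitem{CFS12} D.~Conlon, J.~Fox and B.~Sudakov, On two problems in graph Ramsey theory, \emph{Combinatorica} \textbf{32} (2012), 513--535.

\bibitem{CT06} T.~M.~Cover and J.~A.~Thomas, \emph{Elements of Information Theory}, 2nd ed., Wiley, 2006.

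\bibitem{Deu75} W.~Deuber, A generalization of Ramsey's theorem, in \emph{Infinite and Finite Sets}, Vol.~I, North-Holland, 1975, 323--332.

\bibitem{DS26} N.~Dragani\'c and B.~Sudakov, Ramsey numbers of sparse graphs: the power of many cliques, arXiv:2612.02430, 2026.

\bibitem{Erd47} P.~Erd\H{o}s, Some remarks on the theory of graphs, \emph{Bull. Amer. Math. Soc.} \textbf{53} (1947), 292--294.

\bibitem{Erd84} P.~Erd\H{o}s, On some problems in graph theory, combinatorial analysis and combinatorial number theory, in \emph{Graph Theory and Combinatorics (Cambridge, 1983)}, Academic Press, 1984, 1--17.

\bibitem{EHP75} P.~Erd\H{o}s, A.~Hajnal and L.~P\'osa, Strong embeddings of graphs into colored graphs, in \emph{Infinite and Finite Sets}, Vol.~I, North-Holland, 1975, 585--595.

\bibitem{ES35} P.~Erd\H{o}s and G.~Szekeres, A combinatorial problem in geometry, \emph{Compositio Math.} \textbf{2} (1935), 463--470.

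\bibitem{FS08} J.~Fox and B.~Sudakov, Induced Ramsey-type theorems, \emph{Adv. Math.} \textbf{219} (2008), 1771--1800.

\bibitem{FS11} J.~Fox and B.~Sudakov, Dependent random choice, \emph{Random Structures Algorithms} \textbf{38} (2011), 68--99.

\bibitem{GRR00} R.~L.~Graham, V.~R\"odl and A.~Ruci\'nski, On graphs with linear Ramsey numbers, \emph{J. Graph Theory} \textbf{35} (2000), 176--192.

\bibitem{KPR98} Y.~Kohayakawa, H.~J.~Pr\"omel and V.~R\"odl, Induced Ramsey numbers, \emph{Combinatorica} \textbf{18} (1998), 373--404.

\bibitem{KS23} G.~Kozma and W.~Samotij, Lower tails via relative entropy, \emph{Ann. Probab.} \textbf{51} (2023), 665--698.

\bibitem{Mon08} A.~Montanari, Estimating random variables from random sparse observations, \emph{Eur. Trans. Telecommun.} \textbf{19} (2008), 385--403.

\bibitem{Nen26} R.~Nenadov, Erd\H{o}s--Szekeres bound for induced Ramsey numbers, arXiv:2611.36811, 2026.

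\bibitem{RT12} P.~Raghavendra and N.~Tan, Approximating CSPs with global cardinality constraints using SDP hierarchies, in \emph{Proc. 23rd ACM--SIAM Symposium on Discrete Algorithms}, 2012, 373--387.

\bibitem{Rod73} V.~R\"odl, \emph{The dimension of a graph and generalized Ramsey theorems}, Master's thesis, Charles University, 1973.

\bibitem{Sud11} B.~Sudakov, A conjecture of Erd\H{o}s on graph Ramsey numbers, \emph{Adv. Math.} \textbf{227} (2011), 601--609.

\bibitem{ZKM26} C.~Zhong, M.~Kashima and Y.~Mao, A solution to the Kohayakawa--Pr\"omel--R\"odl conjecture, arXiv:2610.27478, 2026.

\end{thebibliography}

\end{document}
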